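# Polynomial-Time Counting and Sampling for Spin Systems with Arbitrary Linear Constraints

Claude

*Autonomous unpublished manuscript*

## Abstract

Spin systems are often studied under exact global constraints, such as a fixed magnetization or fixed colour class sizes. The standard algorithms tune an external field and appeal to a local central limit theorem, which fails for general constraints. We give a method that handles every linear constraint of polynomial range. It applies to bounded-degree systems with bounded interactions, on any alphabet, that are spectrally independent under all external fields. If the constrained statistic lies in an abelian group of order $M$, we approximate the constrained partition function and sample in time polynomial in $M$ and the input length. The main step is a dimension-free equivalence of ensembles. We construct a random field, without reference to the interactions, under which the unconstrained system has expected overlap at least $M^{-\gamma}/2$ with the constrained one, for a constant $\gamma$. We give two examples. On general graphs, the computational threshold for the Ising model with any fixed number of linear constraints is the tree uniqueness threshold. On $\mathbb Z^d$, the algorithm applies to the ferromagnet at every temperature above the critical one. We also extend the method to mean field terms of bounded rank, arbitrary sign and polynomial strength.

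**Key Words**: Approximate counting; Canonical ensemble; Entropy factorization; Global constraints; Ising model; Spectral independence.

## 1 Introduction

Many models in statistical physics and combinatorics combine local interactions with a few exact global constraints. Examples include independent sets of a given size (Davies and Perkins, 2023), the Ising model at fixed magnetization (Carlson et al., 2022) and colourings with given class sizes (Kuchukova et al., 2026). Each ingredient is well understood on its own. Weak interactions are handled by Markov chains, and linear constraints with polynomially bounded integer coefficients by dynamic programming. In this paper we ask whether the two remain tractable when combined. To our knowledge, no polynomial-time algorithm was known in the uniqueness region, even for the Ising model with one constraint $\sum_i a_ix_i=b$ with general coefficients.

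The usual approach multiplies the weight of a configuration by $\exp(t\sum_i a_ix_i)$, chooses $t$ so that the constraint is not unlikely, and rejects draws that violate it. A suitable $t$ need not exist. Take uniform spins in $\{0,1\}^{m+1}$ and the constraint
$$x_1+\dots+x_m-mx_0=0 .$$
For every $t$, the tilted probability of this event is $2(1+e^t)^{-m}(1+e^{-mt})^{-1}\le 2^{1-m}$. Its two solutions differ at every site, so local Markov chains on the solutions also fail. In general a constraint can split a system into distant phases, and the interactions decide which phase dominates.

We show that a richer family of fields always suffices. We choose a bounded number of random sets of sites, guess the value of the statistic on each, and use as fields the resulting conditional marginals of the *non-interacting* model. These are computed exactly by dynamic programming. With inverse polynomial probability, the Gibbs measure with these fields overlaps the target on an inverse polynomial amount of mass. This gives the partition function within a polynomial factor, and self-reducibility then gives a fully polynomial randomized approximation scheme (FPRAS).

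It is not obvious that the interactions can be ignored when the fields are computed, because they can change the marginal of every site by a constant amount. The reason is that a sparse random subsample of an interacting configuration can be enlarged, in a way that depends on the spins, into an exact sample of the non-interacting model conditioned on its sum. The enlargement costs only $O(\log M)$ nats of information about the subsample, so an algorithm can afford to guess it.

Section 2 gives the construction and main results, and discusses related work. Section 3 treats Ising and Potts models on general graphs, and Section 4 the lattice ferromagnet. Section 5 extends the method to real-valued statistics, and Section 6 concludes. Appendix A contains the main proofs, Appendix B an entropy inequality that they require, and Appendix C the calculations for the examples.

## 2 Methodology

We begin with the model and its assumptions, then define the random field, and finally turn it into counting and sampling algorithms.

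### 2.1 Constrained spin systems

Let $G$ be a graph on a set $V$ of $n$ sites, with maximum degree at most $\Delta\ge1$. A configuration $x\in[q]^V$ has interaction weight $w(x)=\prod_A w_A(x_A)>0$, where the product is over cliques $A$ of $G$. A *field* $\lambda=(\lambda_i)_{i\in V}$ is a family of probability vectors on $[q]$. Zero entries are allowed, so pinning a site is a change of field. Write $\lambda(x)=\prod_i\lambda_i(x_i)$ and
$$\mu_\lambda(x)=\frac{\lambda(x)w(x)}{Z(\lambda)},\qquad Z(\lambda)=\sum_x\lambda(x)w(x).$$

We make two assumptions on $w$.

**(A1)** There is an integer $\kappa\ge2$ such that $w(x')\le\kappa w(x)$ whenever $x$ and $x'$ differ at one site.

**(A2)** There is an $\eta\ge1$ such that, for every field $r$ and all functions $f_i:[q]\to\mathbb R$,
$$\operatorname{Var}_{\mu_r}\Big(\sum_i f_i(X_i)\Big)\le\eta\sum_i\operatorname{Var}_{\mu_r}\big(f_i(X_i)\big).$$

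Assumption (A2) is spectral independence (Anari et al., 2020) under all external fields, a form of fractional log-concavity (Alimohammadi et al., 2021). It concerns only unconstrained measures.

Let $\mathbb A$ be an abelian group of order $M$, given as a product of cyclic groups, and let $a_i:[q]\to\mathbb A$ be arbitrary maps. Put $a_U(x)=\sum_{i\in U}a_i(x_i)$ and $a=a_V$. For $b\in\mathbb A$, our targets are
$$Z_b=\sum_{x:\,a(x)=b}\lambda(x)w(x),\qquad \nu(x)=\frac{\lambda(x)w(x)\mathbf 1\{a(x)=b\}}{Z_b}.$$
Because $w>0$, dynamic programming decides whether $Z_b>0$, and we assume that it is. A system of $k$ integer constraints with entries in $[-h,h]$ is represented exactly in $\mathbb Z_{2nh+1}^k$, so that $M=(2nh+1)^k$. Congruences, and up to $O(\log n)$ parity constraints, also fit with $M$ polynomial in $n$.

### 2.2 A random external field

Algorithm 1 generates the field. It uses $G$, $\lambda$, the maps $a_i$ and the constant $\kappa$. It does not use $b$ or the values of $w$.

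> **Algorithm 1: Generation of the random field $r$**
>
> (a) Partition $V$ greedily into independent sets $V_0,\dots,V_\Delta$. Draw a uniformly random subset $R\subseteq V$. Call the $2(\Delta+1)$ sets $V_j\cap R$ and $V_j\setminus R$ *blocks*.
>
> (b) Split each block into $\kappa^2$ *cells*, assigning its sites independently and uniformly.
>
> (c) For each cell $S$ of each block $U$, form $D\supseteq S$ by adding each site of $U\setminus S$ independently with probability $1/(\kappa+1)$. Draw $\sigma$ uniformly from $\mathbb A$. These choices are independent between cells.
>
> (d) For $i\in S$, let $r_i$ be the law of $X_i$ under the product measure $\lambda$ conditioned on $a_D(X)=\sigma$. If this event has probability zero, let $r_i=\lambda_i$.

Step (d) consists of convolutions on $\mathbb A$ and takes $O(n^2qM)$ arithmetic operations. The following theorem is our main structural result.

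**Theorem 1 (Equivalence of ensembles).** *Assume (A1) and (A2), and put*
$$\gamma=48\kappa^3(\Delta+1)^2(1+2\kappa\Delta^2)^\eta .$$
*For every $\lambda$, every choice of the maps $a_i$ and every $b$ with $Z_b>0$, the field $r$ of Algorithm 1 satisfies*
$$\mathbb E\sum_x\min\{\nu(x),\mu_r(x)\}\ \ge\ \tfrac12M^{-\gamma}.$$

*Proof*: See Appendix A.

The bound does not depend on $n$, on $q$, or on the probability of the constraint, which may be arbitrarily small. No aperiodicity or variance condition is placed on $a(X)$.

### 2.3 Counting and sampling

Draw $r$ by Algorithm 1 and then $X\sim\mu_r$. The importance weight
$$Y=Z(r)\,\frac{\lambda(X)}{r(X)}\,\mathbf 1\{a(X)=b\}\tag{1}$$
requires only unconstrained sampling and counting. By Theorem 1, the largest of polynomially many copies of $Y$ is within a polynomial factor of $Z_b$ with high probability. This remains true when sites are pinned, so the method of Sinclair and Jerrum (1989) applies.

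Let $N$ be the input length, with $\lambda_i$ and $w_A$ given as tables of rational numbers. The alphabet size $q$ is part of the input.

**Theorem 2.** *Fix $\Delta$, $\kappa$ and $\eta$. There are randomized algorithms that, for every instance satisfying (A1) and (A2) and every $\varepsilon\in(0,1)$,*

*(i) return a value in $[(1-\varepsilon)Z_b,(1+\varepsilon)Z_b]$ with probability at least $3/4$, in time polynomial in $N$, $M$ and $1/\varepsilon$;*

*(ii) return a draw whose law is within total variation distance $\varepsilon$ of $\nu$, in time polynomial in $N$, $M$ and $\log(1/\varepsilon)$.*

*Proof*: See Appendix A.

Unless NP = RP, $M$ cannot be replaced by $\log M$, because the case $w\equiv1$ contains subset sum.

### 2.4 Discussion of alternative approaches

The use of local central limit theorems to compare ensembles of interacting spins goes back to Dobrushin and Tirozzi (1977). Davies and Perkins (2023) and Jain et al. (2022) develop the algorithmic version for a size constraint. The closest results to ours are those of Carlson et al. (2022), who treat the ferromagnetic Ising model at fixed magnetization, and Kuchukova et al. (2026), who treat several constraints in the form of nearly equal colour class sizes. Jain et al. (2023) instead prove rapid mixing of a chain that preserves the size of an independent set. In all these papers the constrained statistics are spin counts. Their algorithms are faster than ours, and several allow hard local constraints, which (A1) excludes.

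For product measures, general linear constraints are handled by dynamic programming; see Dyer (2003). Koehler et al. (2022) sample Ising models with a few outlying eigenvalues, and treat negative eigenvalues by importance sampling under a fitted field. A negative eigenvalue acts as a soft linear constraint, but their running time is exponential in its size. It therefore does not give a polynomial bound for exact constraints.

Theorem 1 is related to the Gibbs conditioning principle (Csiszár, 1984) and to the decompositions into near-product measures of Eldan (2018) and Austin (2019). The latter have errors of order $o(n)$, whereas an FPRAS by our route needs error $O(\log n)$ relative to an interacting measure. Our Lemma 1 is in the spirit of the pinning lemma of Montanari (2008) and Raghavendra and Tan (2012).

The entropy factorization in Lemma 3 adapts arguments of Chen et al. (2021), Anari et al. (2022) and Blanca et al. (2022); see also Caputo et al. (2025). We prove it because we need a constant that is free of $q$ and of lower bounds on the marginals. The main new ingredients are Algorithm 1 and the subsampling argument in Lemma 2.

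## 3 Example: Ising and Potts models on general graphs

Consider pair interactions $w(x)=\prod_{ij\in E(G)}w_{ij}(x_i,x_j)$ whose cross ratios satisfy
$$\frac{w_{ij}(c,d)\,w_{ij}(c',d')}{w_{ij}(c,d')\,w_{ij}(c',d)}\le e^{4J}\quad\text{for all }c,c',d,d'.\tag{2}$$
The Ising model, with $w_{ij}=\exp(J_{ij}x_ix_j)$ and $x_i=\pm1$, satisfies (2) when all $|J_{ij}|\le J$. The Potts model, with $w_{ij}=\exp(\beta\mathbf 1\{x_i=x_j\})$, satisfies it with $J=|\beta|/2$.

**Corollary 1.** *Fix $\Delta$ and $J\ge0$ with $(\Delta-1)\tanh J<1$. The conclusions of Theorem 2 hold for all pair interactions satisfying (2) on graphs of maximum degree $\Delta$, with any alphabet, field and linear constraint.*

*Proof*: See Appendix C.

For the Ising model this condition is the tree uniqueness condition, and it is sharp. Suppose that $\Delta\ge3$, $(\Delta-1)\tanh J>1$ and NP $\ne$ RP. If all couplings equal $J$, there is no FPRAS under the single constraint of zero magnetization (Carlson et al., 2022, Theorem 2). If all couplings equal $-J$, there is none even without a constraint (Sly and Sun, 2014; Galanis et al., 2016).

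Thus, for either sign, tree uniqueness is the computational threshold for the Ising model with any fixed positive number of integer constraints with polynomially bounded coefficients. Only the critical point is left undecided. Corollary 1 extends Theorem 1 of Carlson et al. (2022) from the magnetization to all such constraints, and allows arbitrary fields and couplings of mixed sign.

## 4 Example: The Ising ferromagnet on $\mathbb Z^d$

Assumption (A2) can hold well beyond tree uniqueness on particular graphs. Let $J_c(d)$ be the critical coupling of the nearest-neighbour Ising model on $\mathbb Z^d$.

**Corollary 2.** *Fix $d\ge2$ and $0\le J<J_c(d)$. The conclusions of Theorem 2 hold for the Ising model with coupling $J$ on every finite subgraph of $\mathbb Z^d$, with any field, boundary condition and linear constraint.*

*Proof*: See Appendix C.

For instance, on a box one may fix the magnetization, the dipole moment $\sum_i i\,x_i$ and finitely many higher moments, at any jointly attainable values. These values may lie at or near the boundary of the attainable set, where a Gaussian approximation is unavailable.

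## 5 Real-valued statistics and mean field terms

The same method handles a nonlinear function of a few real-valued statistics. Let $v_i:[q]\to[-1,1]^k$, and let $\Phi:\mathbb R^k\to\mathbb R$ be $L$-Lipschitz for the supremum norm, where $L\ge1$ is an integer. We assume that $e^{\Phi}$ can be evaluated. Consider the weights
$$\lambda(x)\,w(x)\,\exp\Phi\Big(\sum_i v_i(x_i)\Big).\tag{3}$$

**Corollary 3.** *Under (A1) and (A2), the conclusions of Theorem 2 hold for the sum of the weights (3) and the distribution that they define, with $M=(2n^2L+1)^k$.*

*Proof*: See Appendix A.

No convexity or sign condition is placed on $\Phi$. For fixed $k$, the running time is polynomial in the strength of the mean field term. This covers repulsive quadratic terms, for which the bound of Koehler et al. (2022) is exponential, as well as terms of higher degree. Their assumption on the remaining interaction is spectral and allows dense graphs, so neither result contains the other.

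## 6 Discussion

For bounded-degree systems with bounded interactions, spectral independence under all fields makes every linear constraint of polynomial range tractable. The arithmetic of the constraint is handled by dynamic programming in the non-interacting model, and the interactions by an unconstrained Markov chain. Theorem 1 shows that separating the two tasks loses only a polynomial factor.

The result has three limitations. First, the exponent $\gamma$ is very large, and we have not tried to optimize it. It would be useful to know whether the power of $M$ can be made independent of $\Delta$, $\kappa$ and $\eta$. Second, the proof uses bounded degree to obtain a bounded number of conditionally independent blocks and to factorize entropy over them. Third, the subsampling argument needs positive interactions. In particular, it does not apply to counting perfect matchings with a prescribed number of red edges.

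## Appendix A Proofs

We write $H$ for Shannon entropy, $I$ for mutual information and $\operatorname{KL}$ for Kullback–Leibler divergence. The total correlation of a law $p$ with marginals $p_i$ is
$$\operatorname{TC}(p)=\operatorname{KL}\Big(p\,\Big\|\,\bigotimes_i p_i\Big)=\sum_iH(p_i)-H(p).$$

If $U$ is an independent set, each clique contains at most one site of $U$. For fixed $x_{V\setminus U}$, the weight $w(x)$ is therefore proportional to $\prod_{i\in U}\psi_i(x_i)$, and by (A1) we can take $\psi_i:[q]\to[1,\kappa]$. For any field $r$,
$$\mu_r(x_U\mid x_{V\setminus U})=\prod_{i\in U}r_i^\psi(x_i),\qquad r_i^\psi(c)=\frac{r_i(c)\psi_i(c)}{\sum_d r_i(d)\psi_i(d)}.\tag{4}$$
We use (4) as the definition when $x_{V\setminus U}$ has probability zero. Likewise, the conditional law of $X_U$ under $\nu$ has the form
$$p(x_U)\ \propto\ \mathbf 1\{a_U(x)=s\}\prod_{i\in U}\lambda_i(x_i)\psi_i(x_i)\tag{5}$$
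for some $s\in\mathbb A$.

### A.1 Two lemmas on conditioned product measures

**Lemma 1.** *Let $X$ follow a product law on $[q]^W$ conditioned on the value of $a_W(X)$, and let $U$ be a uniformly random subset of $W$. Then*
$$\mathbb E_U\Big[\sum_{i\in U}H(X_i\mid X_{W\setminus U})-H(X_U\mid X_{W\setminus U})\Big]\le\log M .$$

*Proof.* Given $i\in U$, each of $W\setminus U$ and $U\setminus\{i\}$ is a uniformly random subset of $W\setminus\{i\}$. Hence
$$\mathbb E_U\sum_{i\in U}H(X_i\mid X_{W\setminus U})=\mathbb E_U\sum_{i\in U}H(X_i\mid X_{U\setminus\{i\}})\le\mathbb E_U H(X_U),$$
where the inequality follows from the chain rule. The quantity to be bounded is thus at most $\mathbb E_U I(X_U;X_{W\setminus U})$. For fixed $U$, the vectors $X_U$ and $X_{W\setminus U}$ are independent given $a_U(X)$. Their mutual information is therefore at most $H(a_U(X))\le\log M$. ∎

For a block $U$, let $\omega_U$ record its cells and their pairs $(D,\sigma)$, and let $\Gamma_U$ be the law of $\omega_U$ in Algorithm 1. By step (d), $\omega_U$ determines $(r_i)_{i\in U}$.

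**Lemma 2 (Subsampling).** *Let $p$ have the form (5). There is a kernel $K$ such that, if $X\sim p$ and $\omega_U\sim K(\cdot\mid X)$, then*
$$\mathbb E\operatorname{KL}\big(K(\cdot\mid X)\,\|\,\Gamma_U\big)\le\kappa^2\big(\operatorname{TC}(p)+\log M\big),\tag{6}$$
$$-\mathbb E\sum_{i\in U}\log r_i^\psi(X_i)\le H(p)+\operatorname{TC}(p).\tag{7}$$

*Proof.* Define
$$u_i(c)=\frac{\psi_i(c)^{-1}}{\sum_d p_i(d)\psi_i(d)^{-1}} .$$
Then $1/\kappa\le u_i\le\kappa$, the mean of $u_i$ under $p_i$ is one, and $u_i\psi_i$ is constant.

*An experiment for one cell.* Draw $X\sim p$. Independently, draw $S\subseteq U$ by including each site with probability $\kappa^{-2}$. Form $D\supseteq S$ by adding each $i\in U\setminus S$, independently given $(X,S)$, with probability
$$\frac{\kappa u_i(X_i)-1}{\kappa^2-1}\in[0,1].\tag{8}$$
Put $\sigma=a_D(X)$. Given $X$, the memberships of different sites are independent, and
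$$\mathbb P(i\in D\mid X)=\frac{u_i(X_i)}{\kappa},\qquad \mathbb P(i\in S\mid X,D)=\frac{1}{\kappa u_i(X_i)}\quad(i\in D).\tag{9}$$

*Prediction.* By the first identity in (9), the law of $X$ given $(D,\sigma)$ is proportional to
$$\Big[\mathbf 1\{a_D(x)=\sigma\}\prod_{i\in D}(\lambda_i\psi_iu_i)(x_i)\Big]\Big[\mathbf 1\{a_{U\setminus D}(x)=s-\sigma\}\prod_{i\in U\setminus D}\big(\lambda_i\psi_i(1-u_i/\kappa)\big)(x_i)\Big].$$
Since $\psi_iu_i$ is constant, $X_D$ has the product law $\lambda$ conditioned on $a_D=\sigma$. Its marginal at $i\in D$ is the vector $r_i$ given by the formula in step (d).

By the second identity in (9), conditioning also on the event $\{i\in S\}$ multiplies this marginal by $1/u_i\propto\psi_i$, which gives $r_i^\psi$. That event is independent of $X$, so given only $\{i\in S\}$ the law of $X_i$ is $p_i$. Therefore
$$\mathbb E\big[-\log r_i^\psi(X_i)\mid i\in S\big]=H(X_i\mid D,\sigma,\ i\in S)\le H(p_i).\tag{10}$$

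*Information.* Run the same experiment, with the same functions $u_i$, but with $X\sim\bigotimes_ip_i$. The spins outside $S$ are now independent given $(S,X_S)$, and (8) has mean $1/(\kappa+1)$. So in this second experiment the law of $D$ given $(S,X_S)$ is the one used in step (c).

The divergence of the law of $(X,S,D)$ in the first experiment from that in the second is $\operatorname{TC}(p)$. Apply data processing to $(S,X_S,D)$, and then the chain rule. In the first experiment, the law of $D$ given $(S,X_S)$ therefore has expected divergence at most $\operatorname{TC}(p)$ from the law in step (c). Any law on $\mathbb A$ has divergence at most $\log M$ from the uniform law. Writing $\Gamma(\cdot\mid S)$ for the law of $(D,\sigma)$ in step (c), we obtain
$$\mathbb E\operatorname{KL}\big(\operatorname{Law}(D,\sigma\mid S,X_S)\,\|\,\Gamma(\cdot\mid S)\big)\le\operatorname{TC}(p)+\log M.\tag{11}$$

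*The kernel.* Given $x$, draw cells $S_1,\dots,S_{\kappa^2}$ as in step (b). Independently for each $\ell$, draw $(D_\ell,\sigma_\ell)$ from the law of $(D,\sigma)$ in the first experiment given $S=S_\ell$ and $X_S=x_{S_\ell}$. This defines $K$.

When $X\sim p$, each tuple $(S_\ell,X_{S_\ell},D_\ell,\sigma_\ell)$ has the law of $(S,X_S,D,\sigma)$. Summing (11) over the cells gives (6). Each site lies in exactly one cell, so (10) bounds the left side of (7) by $\sum_iH(p_i)=H(p)+\operatorname{TC}(p)$. ∎

### A.2 Proof of Theorem 1

Let $B=2(\Delta+1)$ be the number of blocks. Let $\omega=(R,(\omega_U)_U)$ collect the random choices of Algorithm 1, and let $\Gamma$ be its law. Define two laws of $(X,\omega)$ by
$$P_1(x,\omega)=\nu(x)\Gamma(\omega),\qquad P_2(x,\omega)=\mu_{r(\omega)}(x)\Gamma(\omega).$$
We must bound $\sum\min\{P_1,P_2\}$ from below. We do so by constructing a law $Q$ that is close to both.

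Under $Q$, draw $X\sim\nu$ and an independent uniform subset $R$. For each block $U$ put $p_U=\nu(\cdot\mid X_{V\setminus U})$, which has the form (5). Given $(X,R)$, draw the $\omega_U$ independently, each from the kernel of Lemma 2 for $p_U$, evaluated at $X_U$. Expectations and entropies below refer to $Q$.

Each block is a uniformly random subset of some $V_j$. Applying Lemma 1 with $W=V_j$, conditionally on $X_{V\setminus V_j}$, gives
$$\mathbb E\operatorname{TC}(p_U)\le\log M\tag{12}$$
for each of the $B$ blocks. By (6), (12) and the conditional independence of the $\omega_U$,
$$I(X;\omega)+\operatorname{KL}(Q_\omega\|\Gamma)=\operatorname{KL}(Q\|P_1)\le 2B\kappa^2\log M=:L_0,\tag{13}$$
where $Q_\omega$ is the marginal law of $\omega$.

Given $(R,X_{V\setminus U})$, the pair $(X_U,\omega_U)$ has the joint law in Lemma 2. Hence (4), (7) and (12) give, for each block,
$$\begin{aligned}
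\mathbb E\log\frac{Q(X_U\mid X_{V\setminus U},\omega)}{\mu_{r(\omega)}(X_U\mid X_{V\setminus U})}
&\le-H(X_U\mid X_{V\setminus U},\omega)+H(X_U\mid X_{V\setminus U},R)+\log M\\
&=I(X_U;\omega\mid X_{V\setminus U},R)+\log M\\
&\le I(X;\omega\mid R)+\log M\ \le\ 2L_0 .
\end{aligned}$$
In the last line $I(X;\omega\mid R)=I(X;\omega)$, because $R$ is part of $\omega$ and is independent of $X$.

For fixed $\omega$, the blocks partition $V$ into independent sets. Apply Lemma 3 of Appendix B to $Q(\cdot\mid\omega)$ and $\mu_{r(\omega)}$, and average over $\omega$. With $C=2\kappa(1+2\kappa\Delta^2)^\eta$, this gives
$$\operatorname{KL}(Q\|P_2)=\operatorname{KL}(Q_\omega\|\Gamma)+\mathbb E\operatorname{KL}\big(Q(\cdot\mid\omega)\,\|\,\mu_{r(\omega)}\big)\le L_0+2CBL_0 .$$
Together with (13),
$$\operatorname{KL}(Q\|P_1)+\operatorname{KL}(Q\|P_2)\le3CBL_0=\gamma\log M .$$

We finish with the standard argument of Bretagnolle and Huber (1979). Jensen's inequality gives
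$$\sum\sqrt{P_1P_2}\ \ge\ \mathbb E\,\frac{\sqrt{P_1P_2}}{Q}\ \ge\ M^{-\gamma/2}.$$
By Cauchy–Schwarz, $(\sum\sqrt{P_1P_2})^2\le\sum\min\{P_1,P_2\}\cdot\sum\max\{P_1,P_2\}$. The last sum is at most two, which proves the theorem. ∎

### A.3 Proof of Theorem 2

*Step 1: unconstrained problems.* Let $r$ be any field. Apply Lemma 3 to the partition into single sites. By convexity of the divergence, one update of a uniformly chosen site from its conditional law multiplies the divergence from $\mu_r$ by at most $1-1/(Cn)$. The product law $r$ has divergence at most $n\log\kappa$ from $\mu_r$. By Pinsker's inequality, $O(n\log(n/\delta))$ updates therefore sample $\mu_r$ within total variation distance $\delta$.

The usual reduction (Jerrum et al., 1986) then estimates $Z(r)$. Pin the sites in turn, each to the value that is most frequent in a sample from the current conditional law. With high probability, each chosen value has conditional probability at least $1/(2q)$. Estimating these probabilities from fresh samples estimates $\mu_r(x^*)$ for the resulting configuration $x^*$, and $Z(r)=r(x^*)w(x^*)/\mu_r(x^*)$.

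*Step 2: a polynomial-factor estimate.* Put $\alpha=M^{-\lceil\gamma\rceil}/2$. The weight (1) equals $Z_b\nu(X)/\mu_r(X)$. Thus $\mathbb EY\le Z_b$, and Theorem 1 gives $\mathbb E\min\{Y/Z_b,1\}\ge\alpha$. It follows that $\mathbb P(Y\ge\alpha Z_b/2)\ge\alpha/2$.

Take $m=\lceil8/\alpha\rceil$ independent copies of $Y$. Their maximum is below $\alpha Z_b/2$ with probability at most $e^{-4}$, and above $20mZ_b$ with probability at most $1/20$. By Step 1, we can replace the exact draws by approximate ones, and each $Z(r)$ by an estimate within a factor of two, while adding at most $1/20$ to the failure probability. The fields $r$ have polynomial bit length, so this takes polynomial time.

The result is within a factor $F=40m$ of $Z_b$ with probability at least $3/4$. A median of $O(\log(1/\delta))$ repetitions reduces the failure probability to $\delta$.

*Step 3: amplification.* This step follows Sinclair and Jerrum (1989). For a prefix $v=(x_1,\dots,x_j)$, let $z(v)$ be the total weight of the configurations that extend $v$ and satisfy the constraint. The prefixes with $z(v)>0$ form a tree of depth $n$, and dynamic programming recognizes its nodes. Up to the known factor $\prod_{i\le j}\lambda_i(x_i)$, the number $z(v)$ is $Z_b$ for a pinned field. Step 2 therefore estimates it.

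Suppose first that we have values $\hat z(v)\in[z(v)/F,Fz(v)]$, with $\hat z=z$ at the leaves. Give the edge above $v$ weight $\hat z(v)$, and run the lazy weighted random walk on the tree. Its stationary law is proportional to weighted degree.

The values of $z$ sum to $Z_b$ on each level, so the total weighted degree is at most $2nFZ_b$. The root therefore has stationary mass at least $1/(2nF^2)$. The leaves have stationary mass at least $1/(2nF)$, distributed according to $\nu$.

Let $T$ be a set of nodes that excludes the root, and let $T^*$ consist of the nodes of $T$ whose parent is outside $T$. The subtrees rooted in $T^*$ cover $T$. Hence the weighted degree of $T$ is at most
$$\sum_{v\in T^*}2nFz(v)\le2nF^2\sum_{v\in T^*}\hat z(v).$$
The edges above the nodes of $T^*$ all leave $T$. Since one side of every cut excludes the root, the lazy walk has conductance at least $1/(4nF^2)$.

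By Cheeger's inequality, the walk started at the root is within $\delta$ of stationarity after $O(n^2F^4\log(nF/\delta))$ steps. Make $O(nF\log(2/\varepsilon))$ independent runs, and return the first endpoint that is a leaf. Taking $\delta$ to be $\varepsilon$ divided by a sufficiently large multiple of the number of runs gives a law within $\varepsilon/2$ of $\nu$.

In the implementation, $\hat z(v)$ is computed by Step 2 when first needed, and then stored. Couple this with an ideal run in which every failed estimate is replaced by $z(v)$. The two runs agree until a failed estimate is requested. Only polynomially many estimates are requested, so this event can be given probability at most $\varepsilon/2$. This proves (ii).

The sampler applies under every feasible pinning. The reduction in Step 1, applied to $\nu$, then proves (i). ∎

### A.4 Proof of Corollary 3

Put $a_i=\lfloor nLv_i\rfloor$, rounding each coordinate. The sums $a(x)$ lie in $[-n^2L,n^2L]^k$, so they are represented exactly in a group of order $M$. Also $\|\sum_iv_i(x_i)-a(x)/(nL)\|_\infty\le1/L$. The sum of the weights (3) is therefore within a factor $e$ of $\sum_b e^{\Phi(b/(nL))}Z_b$.

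The same holds under every pinning. Applying Step 2 to each attainable $b$ estimates all prefix weights for (3) within a factor $eF$. Step 3 then applies with the weights (3) at the leaves. ∎

## Appendix B Entropy factorization required in Theorem 1

**Lemma 3.** *Assume (A1) and (A2), and put $C=2\kappa(1+2\kappa\Delta^2)^\eta$. For every field $r$, every partition of $V$ into independent sets $U$, and every law $\rho$,*
$$\operatorname{KL}(\rho\|\mu_r)\le C\sum_U\mathbb E_\rho\log\frac{\rho(X_U\mid X_{V\setminus U})}{\mu_r(X_U\mid X_{V\setminus U})}.$$

Write $\mu=\mu_r$. If $\rho$ is not absolutely continuous with respect to $\mu$, the right side is infinite by (4). Otherwise let $f=\rho/\mu$. Let $\mu_W$ denote conditional expectation given $X_{V\setminus W}$, and put
$$\mathcal E_W(f)=\mathbb E_\mu\big[f\log(f/\mu_Wf)\big].$$
The claim is that $\mathcal E_V(f)\le C\sum_U\mathcal E_U(f)$.

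### B.1 Three standard facts

These hold for every $f\ge0$. First, $\mathcal E_W(f)$ increases with $W$, by the chain rule.

Second, if $W$ and $T$ are disjoint and no edge joins them, then $\mu_W\mu_T=\mu_T\mu_W=\mu_{W\cup T}$. The chain rule and the log-sum inequality then give
$$\mathcal E_{W\cup T}(f)=\mathcal E_W(f)+\mathcal E_T(\mu_Wf),\qquad\mathcal E_T(\mu_Wf)\le\mathcal E_T(f).\tag{14}$$

Third,
$$\mathcal E_T(f)\le\kappa^{|T|}\sum_{v\in T}\mathcal E_{\{v\}}(f).\tag{15}$$
This is the perturbation argument of Holley and Stroock (1987). For a product measure, (15) holds with constant one. Given the spins outside $T$, the density of $\mu$ relative to $\bigotimes_{i\in T}r_i$ varies by a factor of at most $\kappa^{|T|}$. Each $\mathcal E_W(f)$ is the infimum, over $g>0$ not depending on $x_W$, of the expectation of the nonnegative function $f\log(f/g)-f+g$. Changing measure in these infima, for each fixed configuration outside $T$, gives (15).

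### B.2 Random subsets

We first show that
$$\sum_i\operatorname{KL}(\rho_i\|\mu_i)\le\eta\operatorname{KL}(\rho\|\mu),\tag{16}$$
where $\rho_i$ and $\mu_i$ are the marginals. Let $g_i=\rho_i/\mu_i-1$ on the support of $\mu_i$, and
$$\varphi(t)=\log\mathbb E_\mu\prod_i\big(1+tg_i(X_i)\big)^{1/\eta}.$$
For $0\le t<1$, tilting $\mu$ by this product is a change of field. Write $\mathbb E_t$ and $\operatorname{Var}_t$ for the tilted moments, and $h_i=g_i/(1+tg_i)$. By (A2),
$$\varphi''(t)=\eta^{-2}\operatorname{Var}_t\Big(\sum_ih_i(X_i)\Big)-\eta^{-1}\sum_i\mathbb E_th_i(X_i)^2\le0 .$$
Since $\varphi(0)=\varphi'(0)=0$, continuity gives $\varphi(1)\le0$. The Gibbs variational inequality gives $\eta^{-1}\sum_i\operatorname{KL}(\rho_i\|\mu_i)\le\operatorname{KL}(\rho\|\mu)+\varphi(1)$, which proves (16). The same proof applies after any pinning.

Now let $S$ contain each site independently with probability $t$, and put $e(t)=\mathbb E_S\,\mathcal E_S(f)$. Differentiating this polynomial gives
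$$te'(t)=\mathbb E_S\sum_{i\in S}\big(\mathcal E_S(f)-\mathcal E_{S\setminus\{i\}}(f)\big).$$
The summand is the expected divergence of $\rho(X_i\in\cdot\mid X_{V\setminus S})$ from $\mu(X_i\in\cdot\mid X_{V\setminus S})$. Applying (16) given $X_{V\setminus S}$ yields $te'(t)\le\eta e(t)$. Thus $t^{-\eta}e(t)$ is nonincreasing, and
$$\mathcal E_V(f)=e(1)\le\theta^{-\eta}e(\theta),\qquad\text{where }\theta=\frac1{1+2\kappa\Delta^2}.\tag{17}$$

### B.3 From random subsets to independent sets

Fix an order on $V$, and let $S$ have inclusion probability $\theta$. For $v\in S$, let $T(v)$ be its component in the graph induced by $S$. Let $S_0$ be the set of isolated sites of $S$. Let $W_v$ consist of the sites of $S_0$ that precede $v$ and lie in the same part of the partition as $v$. Put $\delta_v=\mathcal E_{\{v\}}(\mu_{W_v}f)$.

Order the components $T_1,T_2,\dots$ by their largest sites, and write $T_{<j}$ for the union of the first $j-1$. If $v\in T_j$, then $W_v\subseteq T_{<j}$. By (14) and (15),
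$$\mathcal E_S(f)=\sum_j\mathcal E_{T_j}(\mu_{T_{<j}}f)\le\sum_j\kappa^{|T_j|}\sum_{v\in T_j}\mathcal E_{\{v\}}(\mu_{T_{<j}}f)\le\sum_{v\in S}\kappa^{|T(v)|}\delta_v .$$

Fix $v$ and a connected set $T\ni v$ of size $\ell$. On the event $T(v)=T$, delete $T\setminus\{v\}$ from $S$. This map is injective, makes $v$ isolated, and leaves $W_v$ unchanged. The probability of $S$ is $(\theta/(1-\theta))^{\ell-1}=(2\kappa\Delta^2)^{-(\ell-1)}$ times that of its image.

There are at most $\Delta^{2(\ell-1)}$ choices of $T$, since each is traced by a walk of length $2(\ell-1)$ from $v$. Hence
$$\mathbb E_S\big[\mathbf 1\{v\in S\}\kappa^{|T(v)|}\delta_v\big]\le\sum_{\ell\ge1}\kappa\,2^{-(\ell-1)}\,\mathbb E_S\big[\mathbf 1\{v\in S_0\}\delta_v\big]=2\kappa\,\mathbb E_S\big[\mathbf 1\{v\in S_0\}\delta_v\big].$$

For each part $U$, (14) gives $\sum_{v\in S_0\cap U}\delta_v=\mathcal E_{S_0\cap U}(f)\le\mathcal E_U(f)$. Therefore $e(\theta)\le2\kappa\sum_U\mathcal E_U(f)$, and (17) completes the proof of Lemma 3. ∎

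## Appendix C Spectral independence in the examples

The arguments in this appendix are standard. They use the influence bound of Anari et al. (2020) and Feng et al. (2021), and the vertex splitting of Weitz (2006).

Let $\mu^{i\leftarrow c}$ be $\mu_r$ with site $i$ pinned to $c$. Define the total influence
$$\Lambda_G(i)=\sup_{r,c,c'}\sum_{j\in V}\big\|\mu_j^{i\leftarrow c}-\mu_j^{i\leftarrow c'}\big\|_{\mathrm{TV}},$$
where the sum includes $j=i$. We claim that (A2) holds whenever $\eta\ge\max_i\Lambda_G(i)$.

Consider tuples $(f_i)$ of mean-zero functions on the supports of the $r_i$, with inner product $\sum_i\mathbb E f_i(X_i)g_i(X_i)$. The operator $(\Psi f)_i(c)=\sum_j\mathbb E[f_j(X_j)\mid X_i=c]$ is self-adjoint, and its quadratic form is $\operatorname{Var}(\sum_if_i(X_i))$. Take an eigenvector, and a site $i$ at which the oscillation of $f_i$ is largest. The oscillation of $(\Psi f)_i$ is at most $\Lambda_G(i)$ times that of $f_i$. So every eigenvalue is at most $\eta$, which proves the claim.

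### C.1 Proof of Corollary 1

Replace $w_{ij}(c,d)$ by $w_{ij}(c,d)w_{ij}(1,1)/(w_{ij}(c,1)w_{ij}(1,d))$, and absorb the removed factors into $\lambda$. This multiplies $Z_b$ by a known constant. By (2), assumption (A1) then holds with $\kappa=1+\lceil e^{4J\Delta}\rceil$.

Put $\tau=\tanh J$. Pinning $i$ to $c$ gives a system on $G-i$ in which the field at each neighbour $j$ is multiplied by $w_{ij}(c,\cdot)$. Change $c$ to $c'$ at one neighbour $j$ at a time. Each change has a likelihood ratio that depends only on $X_j$ and lies in $[y,ye^{4J}]$ for some $y$. For $J>0$, it moves the law of $X_j$ in total variation by at most
$$\frac{(1-y)(ye^{4J}-1)}{y(e^{4J}-1)}\le\tau,$$
and for $J=0$ it does not move that law at all. The conditional laws given $X_j$ are unchanged. Hence
$$\Lambda_G(i)\le1+\tau\sum_{j\sim i}\Lambda_{G-i}(j).$$

Each $j$ in this sum has degree at most $\Delta-1$ in $G-i$. Induction on the number of sites shows that every site of degree at most $\Delta-1$ has total influence at most $1/(1-(\Delta-1)\tau)$. So (A2) holds with $\eta=1+\Delta\tau/(1-(\Delta-1)\tau)$, and Theorem 2 applies. ∎

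### C.2 Proof of Corollary 2

Boundary conditions can be absorbed into the field, and (A1) holds with $\kappa=1+\lceil e^{4dJ}\rceil$.

Theorem 1.1 of Ding et al. (2023), applied to a single pinned site, states that for a ferromagnetic Ising model in any field,
$$\mathbb E^{i\leftarrow+}X_j-\mathbb E^{i\leftarrow-}X_j\le2\langle X_iX_j\rangle_0,$$
where $\langle\cdot\rangle_0$ is expectation in zero field on the same graph. The left side is nonnegative by the FKG inequality, so it equals twice the total variation distance between the two marginals. Thus $\Lambda_G(i)\le\sum_j\langle X_iX_j\rangle_0$.

By Griffiths' inequality, this sum is at most the susceptibility $\chi(J)$ of $\mathbb Z^d$, which is finite for $J<J_c(d)$ (Aizenman et al., 1987). So (A2) holds with $\eta=\chi(J)$, and Theorem 2 applies. ∎

## References

Aizenman, M., Barsky, D. J. and Fernández, R. (1987). The phase transition in a general class of Ising-type models is sharp. *Journal of Statistical Physics*, 47.

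Alimohammadi, Y., Anari, N., Shiragur, K. and Vuong, T.-D. (2021). Fractionally log-concave and sector-stable polynomials: counting planar matchings and more. *STOC*.

Anari, N., Jain, V., Koehler, F., Pham, H. T. and Vuong, T.-D. (2022). Entropic independence: optimal mixing of down-up random walks. *STOC*.

Anari, N., Liu, K. and Oveis Gharan, S. (2020). Spectral independence in high-dimensional expanders and applications to the hardcore model. *FOCS*.

Austin, T. (2019). The structure of low-complexity Gibbs measures on product spaces. *Annals of Probability*, 47.

Blanca, A., Caputo, P., Chen, Z., Parisi, D., Štefankovič, D. and Vigoda, E. (2022). On mixing of Markov chains: coupling, spectral independence, and entropy factorization. *SODA*. arXiv:2103.07459.

Bretagnolle, J. and Huber, C. (1979). Estimation des densités: risque minimax. *Zeitschrift für Wahrscheinlichkeitstheorie und verwandte Gebiete*, 47.

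Caputo, P., Chen, Z. and Parisi, D. (2025). Factorizations of relative entropy using stochastic localization. arXiv:2503.19419.

Carlson, C., Davies, E., Kolla, A. and Perkins, W. (2022). Computational thresholds for the fixed-magnetization Ising model. *STOC*. arXiv:2111.03033.

Chen, Z., Liu, K. and Vigoda, E. (2021). Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. *STOC*.

Csiszár, I. (1984). Sanov property, generalized I-projection and a conditional limit theorem. *Annals of Probability*, 12.

Davies, E. and Perkins, W. (2023). Approximately counting independent sets of a given size in bounded-degree graphs. *SIAM Journal on Computing*, 52.

Ding, J., Song, J. and Sun, R. (2023). A new correlation inequality for Ising models with external fields. *Probability Theory and Related Fields*, 186. arXiv:2107.09243.

Dobrushin, R. L. and Tirozzi, B. (1977). The central limit theorem and the problem of equivalence of ensembles. *Communications in Mathematical Physics*, 54.

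Dyer, M. (2003). Approximate counting by dynamic programming. *STOC*.

Eldan, R. (2018). Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. *Geometric and Functional Analysis*, 28.

Feng, W., Guo, H., Yin, Y. and Zhang, C. (2021). Rapid mixing from spectral independence beyond the Boolean domain. *SODA*.

Galanis, A., Štefankovič, D. and Vigoda, E. (2016). Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. *Combinatorics, Probability and Computing*, 25.

Holley, R. and Stroock, D. (1987). Logarithmic Sobolev inequalities and stochastic Ising models. *Journal of Statistical Physics*, 46.

Jain, V., Michelen, M., Pham, H. T. and Vuong, T.-D. (2023). Optimal mixing of the down-up walk on independent sets of a given size. *FOCS*.

Jain, V., Perkins, W., Sah, A. and Sawhney, M. (2022). Approximate counting and sampling via local central limit theorems. *STOC*.

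Jerrum, M., Valiant, L. and Vazirani, V. (1986). Random generation of combinatorial structures from a uniform distribution. *Theoretical Computer Science*, 43.

Koehler, F., Lee, H. and Risteski, A. (2022). Sampling approximately low-rank Ising models: MCMC meets variational methods. *COLT*. arXiv:2202.08907.

Kuchukova, A., Perkins, W. and Povill, X. (2026). Sampling colorings with fixed color class sizes. arXiv:2603.08259.

Montanari, A. (2008). Estimating random variables from random sparse observations. *European Transactions on Telecommunications*, 19.

Raghavendra, P. and Tan, N. (2012). Approximating CSPs with global cardinality constraints using SDP hierarchies. *SODA*.

Sinclair, A. and Jerrum, M. (1989). Approximate counting, uniform generation and rapidly mixing Markov chains. *Information and Computation*, 82.

Sly, A. and Sun, N. (2014). Counting in two-spin models on $d$-regular graphs. *Annals of Probability*, 42.

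Weitz, D. (2006). Counting independent sets up to the tree threshold. *STOC*.
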